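\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\IDiam}{IDiam}
\DeclareMathOperator{\EDiam}{EDiam}

\begin{document}

\title[Groups of small filling diameter]{Groups of small filling diameter with unsolvable word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely presented group with unsolvable word problem in which every loop of length $n$ bounds a disc contained in a ball of radius $Cn$. Hence there is no computable bound on the intrinsic diameter function of a group in terms of its extrinsic diameter function. The gap found by Bridson and Riley was polynomial. We also prove that a finitely generated group embeds in a finitely presented group with polynomial intrinsic diameter function if and only if its word problem is in EXPTIME.
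\end{abstract}


\maketitle

\section{Introduction}

The diameter of a disc filling a loop can be measured inside the disc or in the surrounding space. We ask what a bound on either diameter says about the difficulty of contracting loops, when the space is the Cayley complex of a finitely presented group. Our main result is

\begin{theorem} \label{main}
There exist a finitely presented group $G$ and a constant $C$, such that $G$ contains every finitely generated recursively presented group, and every word of length $n$ representing the identity in $G$ bounds a van Kampen diagram of extrinsic diameter $\leq Cn$.

In particular, the extrinsic diameter function of $G$ is linear, its word problem is unsolvable, and its intrinsic diameter function has no computable upper bound.
\end{theorem}

Here are the definitions (see \cite{R}). Fix a finite presentation. A word is \emph{null} if it represents the identity. The \emph{intrinsic diameter} of a van Kampen diagram is the diameter of its $1$-skeleton. Its \emph{extrinsic diameter} is the diameter of the image of its vertex set in the Cayley graph. Minimizing over diagrams with a given boundary word, and then maximizing over null words of length $\leq n$, we obtain functions $\IDiam(n) \geq \EDiam(n)$. Write $f \preceq g$ if $f(n) \leq Cg(Cn+C)+Cn+C$ for some $C$, and $f \simeq g$ if $f \preceq g \preceq f$. Up to $\simeq$ both functions depend only on the group \cite{BR}.

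Filling diameters of groups go back to S. Gersten \cite{Ge} and M. Gromov \cite{Gr}. D.~Cohen \cite{Co} and Gersten \cite{Ge} bounded the Dehn function by a double exponential of $\IDiam(n)+n$. So a computable bound on $\IDiam$ solves the word problem.

M. Bridson and T. Riley \cite{BR} found the first groups for which the two diameters differ. For every $\alpha>0$ they constructed a group with $\EDiam(n) \preceq n^{\beta}$ and $\IDiam(n) \succeq n^{\alpha+\beta}$ for some $\beta$. We know of no larger gap in the literature. This leaves the problem of whether $\IDiam$ can be bounded in terms of $\EDiam$ at all, and in particular whether a computable bound on $\EDiam$ solves the word problem. Theorem \ref{main} shows that there is no computable bound of this kind. It is optimal in two respects: $\EDiam$ grows at least linearly in an infinite group, and every finitely generated subgroup of a finitely presented group is recursively presented.

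The same phenomenon occurs for Riemannian manifolds.

\begin{theorem} \label{manifold}
For every $d \geq 4$ there exist a closed Riemannian $d$-manifold and a constant $C$, such that in the universal cover every loop of length $\ell$ bounds a disc whose image has diameter $\leq C\ell+C$, while no computable function of $\ell$ bounds the infimal intrinsic diameter of a filling disc.
\end{theorem}

A bound on the intrinsic diameter does restrict the subgroups, and for polynomial bounds we find the exact restriction. Recall that EXPTIME is the class of problems solvable in deterministic time $2^{p(n)}$ for some polynomial $p$.

\begin{theorem} \label{intrinsic}
A finitely generated group embeds in a finitely presented group with polynomially bounded $\IDiam$ if and only if its word problem is in EXPTIME. The embedding can be chosen to be undistorted.
\end{theorem}

The ``only if'' part is known (see \cite{Bi}). The closest earlier result is the theorem of J.-C. Birget, A. Olshanskii, E. Rips and M. Sapir \cite{BORS}, which relates polynomial Dehn functions to NP in the same way. We use it in the proof.

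Our starting point is the construction of Y. Liokumovich \cite{L}, which develops an idea of S. Frankel and M. Katz \cite{FK}. He glues a disc of bounded radius to a large ternary tree. In a variant that he credits to F. Balacheff, the disc consists of many unit triangles with a common vertex. The common vertex keeps the diameter small, however complicated the tree is. In the same spirit we fill null words by discs assembled from pieces, so that

\begin{enumerate}
\item each piece has small diameter;
\item each piece passes through the base point;
\item the pattern in which the pieces are glued records a long computation.
\end{enumerate}

For Theorem \ref{intrinsic} the pattern is a tree of exponential height, and the pieces have a common vertex in the disc, as in \cite{L}. For Theorem \ref{main} the pattern is an arbitrary van Kampen diagram. Its vertices stay distinct in the disc, but all of them are mapped to one point of the Cayley graph. The hardness of the computation takes the place of the combinatorial estimate in \cite{L}.

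Several algebraic tools are borrowed. Conjugating a subgroup onto the graph of a homomorphism is G. Higman's rope trick \cite{H}; see also the mitoses of \cite{BDH}. Storing a sequence of elements in an unrestricted wreath product is due to B.~H. and H.~Neumann \cite{NN}. An ascending HNN extension of a universal group was used for homological purposes in \cite{BDM}. Computing in a finite simple group goes back to \cite{MR} and \cite{Ba}. For HNN extensions and Britton's lemma we refer to \cite{LS}.

Section 2 expresses both diameters algebraically. In Section 3 we fill the null words of a subgroup, and in Section 4 we pass to all null words and prove Theorems \ref{main} and \ref{manifold}. Theorem \ref{intrinsic} is proved in Section 5.

\section{Upper bounds from products of relators}

Let $\langle S \mid T \rangle$ be a finite presentation of a group $P$. Denote by $F(S)$ the free group on $S$ and by $B(D) \subset P$ the ball of radius $D$ about the identity. A relation $r=r'$ stands for the relator $rr'^{-1}$. Applying it changes a word $urv$ into $ur'v$, or conversely. In $F(S)$ this is left multiplication by $u(rr'^{-1})^{\mp1}u^{-1}$.

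For $Z \subset P$ let $N(Z)$ be the subgroup of $F(S)$ generated by all $uru^{-1}$, where $r \in T$ and $u$ is a word \emph{of any length} representing an element of $Z$. For every word $v$ we have
\begin{equation} \label{conj}
vN(Z)v^{-1}=N(vZ).
\end{equation}
In particular, every null word normalizes $N(Z)$.

\begin{lemma} \label{ball}
Let $\ell$ be the maximal length of a relator. If $|w| \leq D$ and $w \in N(B(D))$, then $w$ bounds a van Kampen diagram whose vertices are mapped into $B(D+\ell)$.
\end{lemma}

\begin{proof}
Let $Y$ be the union of the cells of the Cayley complex that have all their vertices in $B(D+\ell)$. It is connected and contains the loop $w$. By assumption $w$ is contractible in the union of $Y$ and the Cayley graph. This union retracts onto $Y$: send the vertices outside $Y$ to the identity and the edges outside $Y$ to paths in $Y$. So $w$ is contractible in $Y$, and we apply van Kampen's lemma to $Y$.
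\end{proof}

For the intrinsic diameter one has to bound the lengths of the words $u$ themselves. Namely, up to $\simeq$, $\IDiam(n)$ is the least $D$ such that every null word of length $\leq n$ lies in the subgroup
\begin{equation} \label{ND}
\langle\, uru^{-1} : r \in T,\ |u| \leq D \,\rangle \leq F(S)
\end{equation}
(see \cite[Section 1]{GR} or \cite[Section 2]{Bi}).

The generators in (\ref{ND}) have total length $2^{O(D)}$. By folding \cite{St}, membership of a word of length $n$ in this subgroup can be decided in time polynomial in $n+2^{D}$. Therefore a computable bound on $\IDiam$ solves the word problem. A polynomial bound puts the word problem of the group, and of each finitely generated subgroup, in EXPTIME. This is the ``only if'' part of Theorem \ref{intrinsic}.

\section{Large discs that stay close to their boundary}

Let $U=\langle A \mid R \rangle$ be a finite presentation. Suppose that $P=\langle S \mid T\rangle$ with $A \subset S$ and $R \subset T$. For a word $w$ in $A$ let $Z_m(w) \subset P$ be the set of products of at most $m$ factors, each of which is a generator from $S$, a prefix of $w$, or the inverse of one of these.

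\begin{proposition} \label{collapse}
One can choose a finite presentation $P=\langle S \mid T\rangle$ as above and an integer $m \geq 1$, so that $U \rightarrow P$ is injective and every null word $w$ of $U$ lies in $N(Z_m(w))$.
\end{proposition}

\textbf{1. Plan of the proof}

Define $f_0: U \times U \rightarrow U$ by
$$f_0(p,q)= \begin{cases} p & \text{if } q \neq 1,\\ 1 & \text{if } q=1. \end{cases}$$
For every $q$ the map $f_0(\cdot,q)$ is a homomorphism, and $f_0(q,q)=q$. In steps 2 and 3 we express $f_0$ by a word $\zeta(x,y)$ with constants in a larger group. The properties of $f_0$ become finitely many laws for $\zeta$. In steps 4 and 5 we find a finite presentation in which every instance of these laws has a small filling. In step 6 we apply $\zeta(\cdot,w)$ to a diagram for $w$. This sends all vertices of the diagram to the identity, and it changes the boundary word only by instances of the laws.

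\medskip
\textbf{2. A group in which functions can be evaluated}

Let $\Gamma$ be any group containing $U$. Let $\mathcal{F}$ be the group of all functions $U \times U \rightarrow \Gamma$ under pointwise multiplication. Form $H=\mathcal{F} \rtimes (U \times U)$, where
$$(gfg^{-1})(h)=f(hg) \qquad (f \in \mathcal{F},\ g,h \in U \times U).$$
For $c \in \Gamma$ let $\hat c \in \mathcal{F}$ be the constant function with value $c$. For $u \in U$ put $\lambda(u)=(u,1)$ and $\mu(u)=(1,u)$, regarded as elements of $H$.

Let $\mathcal{E}(\Gamma)$ be the HNN extension of $H \times \Gamma$ with stable letters $t,k_0,k_1,k_2$ and relations
\begin{gather*}
tft^{-1}=f \cdot f(1,1) \qquad (f \in \mathcal{F}),\\
k_0uk_0^{-1}=\hat u, \quad k_1uk_1^{-1}=\lambda(u), \quad k_2uk_2^{-1}=\mu(u) \qquad (u \in U).
\end{gather*}
Here $f(1,1)$ and $u$ lie in the direct factor $\Gamma$. Each of the four maps is an injective homomorphism, so $H \times \Gamma$ embeds in $\mathcal{E}(\Gamma)$. We regard $U \leq \Gamma$ as a subgroup of $\mathcal{E}(\Gamma)$.

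\medskip
\textbf{3. A word for the function $f_0$}

Let $\Gamma_1=\mathcal{E}(U)$. For $p,q \in U$ put $g=k_1pk_1^{-1}k_2qk_2^{-1}=(p,q)$. The function $gf_0g^{-1}$ takes the value $f_0(p,q)$ at $(1,1)$. Hence in $\Gamma_1$ we have
$$f_0(p,q)=(gf_0g^{-1})^{-1}\, t\, (gf_0g^{-1})\, t^{-1}.$$
So there are a finite alphabet $S_1 \supset A$, whose letters name elements of $\Gamma_1$, and a word $\zeta(x,y)$ in $S_1$ and two variables, such that $\zeta(p,q)=f_0(p,q)$ in $\Gamma_1$ for all $p,q \in U$. We need nothing else about $\Gamma_1$.

Let $\phi_y: F(A) \rightarrow F(S_1 \cup \{y\})$ be the homomorphism with $\phi_y(a)=\zeta(a,y)$ for $a \in A$. The following equations hold in $\Gamma_1$ for all values of $x$ and $y$ in $U$:
\begin{align}
\zeta(xa,y)&=\zeta(x,y)\,\phi_y(a) && (a \in A^{\pm1}), \label{law1}\\
\zeta(1,y)&=1, \label{law2}\\
\phi_y(r)&=1 && (r \in R), \label{law3}\\
\zeta(y,y)&=y, \label{law4}\\
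\zeta(a,1)&=1 && (a \in A). \label{law5}
\end{align}
The first three hold because $f_0(\cdot,q)$ is a homomorphism, and the last two by the definition of $f_0$. Write each equation as a relator $\rho(x,y)$. We call these finitely many words the \emph{laws}.

\medskip
\textbf{4. The presentation}

From now on $t$, $k_i$, $\lambda$, $\mu$ and the hats refer to $\Gamma_2=\mathcal{E}(\Gamma_1)$. Let $\xi,\eta \in \Gamma_2$ be the coordinate functions, $\xi(p,q)=p$ and $\eta(p,q)=q$. Take the alphabet
$$S=S_1 \sqcup \hat S_1 \sqcup \lambda(A) \sqcup \mu(A) \sqcup \{\xi,\eta,t,k_0,k_1,k_2\}.$$
For a word $v$ we denote by $\hat v$, $\lambda(v)$, $\mu(v)$ its letter-by-letter copies. For a law $\rho$, the word $\hat\rho$ is obtained by putting hats on the letters of $S_1$.

Let $T$ consist of $R$ and the following relations, for all $a \in A^{\pm1}$ and $c,c' \in S_1^{\pm1}$. Commutation relations are included with all choices of signs.

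\begin{enumerate}[(a)]
\item $k_0ak_0^{-1}=\hat a$, \ $k_1ak_1^{-1}=\lambda(a)$, \ $k_2ak_2^{-1}=\mu(a)$.
\item $\lambda(a)\xi=\xi\hat a\lambda(a)$, and $\lambda(a)$ commutes with $\eta$ and $\hat c$.
\item $\mu(a)\eta=\eta\hat a\mu(a)$, and $\mu(a)$ commutes with $\xi$ and $\hat c$.
\item $t\hat c=\hat c\,c\,t$; \ $t$ commutes with $\xi$ and $\eta$; \ $c$ commutes with $\xi$, $\eta$ and $\hat c'$.
\item $\hat\rho(\xi,\eta)=1$ for every law $\rho$.
\end{enumerate}

All of these hold in $\Gamma_2$. Relations (a) hold by definition. The function $\lambda(a)\xi\lambda(a)^{-1}$ takes the value $pa$ at $(p,q)$, while $\eta$ and $\hat c$ do not depend on $p$. This gives (b), and (c) is symmetric. For (d) use that $\xi(1,1)=\eta(1,1)=1$ and that $c$ lies in the direct factor $\Gamma_1$. Finally, $\hat\rho(\xi,\eta)$ is the function $(p,q) \mapsto \rho(p,q)$, which is identically $1$.

Let $P=\langle S \mid T\rangle$. The composition $U \rightarrow P \rightarrow \Gamma_2$ is injective, so $U$ embeds in $P$.

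\medskip
\textbf{5. Filling the laws}

\begin{lemma} \label{laws}
There exists $m$ such that $\rho(p,q) \in N(Z_m(w))$ for every law $\rho$, every word $w$ in $A$, and all prefixes $p,q$ of $w$.
\end{lemma}

\begin{proof}
In this proof ``bounded'' means bounded independently of $w$, $p$ and $q$. A \emph{block} is a single letter or one of the words $v^{\pm1}$, $\hat v^{\pm1}$, $\lambda(v)^{\pm1}$, $\mu(v)^{\pm1}$, where $v$ is a subword of $w$. A subword is a quotient of two prefixes, so by (a) every block represents an element of $Z_4(w)$. Call a word \emph{short} if it consists of a bounded number of blocks. Prefixes of short words are short.

Write $u \approx u'$ if $uu'^{-1} \in N(Z_m(w))$ for a bounded $m$. This relation is preserved by right multiplication by any word and, by (\ref{conj}), by left multiplication by a short word. Suppose that $u$ is transformed into $u'$ by applying relations, and that all intermediate words consist of at most $k$ blocks. Then $uu'^{-1} \in N(Z_{4k}(w))$, regardless of the number of steps. This gives three rules.

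First, let $u$ and $v$ be short words such that each letter of $u$ commutes with each letter of $v$ by a relation in $T$. Then $uv \approx vu$. Indeed, move the letters of $u$ across $v$ one at a time, starting with the last. The intermediate words are $u'v'zv''u''$, where $u=u'zu''$, $v=v'v''$ and $z$ is a letter.

Second,
\begin{equation} \label{shift}
\lambda(p)\,\xi \approx \xi\,\hat p\,\lambda(p), \qquad \mu(q)\,\eta \approx \eta\,\hat q\,\mu(q).
\end{equation}
For $p=p'ap''$ with $a$ a letter, relations (b) transform
$$\lambda(p')\lambda(a)\,\xi\,\hat p''\lambda(p'') \quad \text{into} \quad \lambda(p')\,\xi\,\hat a\,\hat p''\lambda(a)\lambda(p'')$$
through short words. Doing this for all letters of $p$ from right to left gives the first formula. The second follows from (c) in the same way.

Third,
\begin{equation} \label{eval}
t\,\hat p \approx \hat p\,p\,t, \qquad t\,\hat q \approx \hat q\,q\,t.
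\end{equation}
Here relations (d) transform $\hat p'p'\,t\,\hat a\,\hat p''$ into $\hat p'\hat a\,p'a\,t\,\hat p''$ through short words, and we go through $p$ from left to right.

The length of $\rho$ is bounded, so we can apply these rules to its letters one after another. Put $\Omega=\hat\rho(\xi\hat p,\eta\hat q)$. The first two rules give
$$\mu(q)\,\hat\rho(\xi,\eta)\,\mu(q)^{-1} \approx \hat\rho(\xi,\eta\hat q), \qquad
\lambda(p)\,\hat\rho(\xi,\eta\hat q)\,\lambda(p)^{-1} \approx \Omega.$$
By (e) it follows that $\Omega \approx 1$, and so $t\Omega t^{-1} \approx 1$.

On the other hand, by (d) and (\ref{eval}), $t\Omega t^{-1}$ is equivalent to the word obtained from $\rho$ by the substitution $c \mapsto \hat c\,c$, $x \mapsto \xi\hat p\,p$, $y \mapsto \eta\hat q\,q$. By the first rule we can move the blocks written in $S_1$ to the right end, keeping their order. This gives $t\Omega t^{-1} \approx \Omega\,\rho(p,q)$. Hence $\rho(p,q) \approx 1$.
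\end{proof}

\textbf{6. Filling a null word}

Let $w=a_1 \cdots a_n$ be a null word of $U$, and let $w_i=a_1 \cdots a_i$. Take $m$ from Lemma \ref{laws} and put $N=N(Z_m(w))$. Let $\phi_w:F(A) \rightarrow F(S)$ be obtained from $\phi_y$ by substituting $w$ for $y$.

Lemma \ref{laws}, applied to (\ref{law4}), (\ref{law1}) and (\ref{law2}), gives equalities of cosets
$$Nw=N\zeta(w,w), \qquad N\zeta(w_i,w)=N\zeta(w_{i-1},w)\,\phi_w(a_i), \qquad N\zeta(1,w)=N.$$
By induction $N\zeta(w_i,w)=N\phi_w(w_i)$ for all $i$. Therefore
\begin{equation} \label{coset}
Nw=N\phi_w(w).
\end{equation}

Since $w$ is null in $U$, we have $w=\prod_j u_jr_j^{\pm1}u_j^{-1}$ in $F(A)$ with $r_j \in R$. We have no control over the number of factors or the lengths of the $u_j$. Apply $\phi_w$:
$$\phi_w(w)=\prod_j \phi_w(u_j)\,\phi_w(r_j)^{\pm1}\,\phi_w(u_j)^{-1}.$$
By Lemma \ref{laws} and (\ref{law3}), each $\phi_w(r_j)$ lies in $N$.

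The word $w$ is null in $P$, and by Lemma \ref{laws} the law (\ref{law5}) holds in $P$. So in $P$ we have $\zeta(a,w)=\zeta(a,1)=1$ for all $a \in A$. Thus every $\phi_w(u_j)$ is a null word of $P$, and it normalizes $N$ by (\ref{conj}). We conclude that $\phi_w(w) \in N$, and then $w \in N$ by (\ref{coset}). Proposition \ref{collapse} is proved.

\begin{remark}
Geometrically, we take a diagram for $w$ over $U$, replace each edge labelled $a$ by the path $\zeta(a,w)$, and replace each face by a disc given by Lemma \ref{laws}. All of these pieces pass through the identity. The reason is that $w=1$ in $P$, but the disc does not have to contain a proof of this fact. This is why the argument bounds only the extrinsic diameter.
\end{remark}

\section{Groups of small extrinsic diameter}

We now prove Theorem \ref{main}. By a theorem of Higman \cite{H} there is a finitely presented group $U=\langle A \mid R\rangle$ that contains every finitely generated recursively presented group. Let $P=\langle S \mid T\rangle$ and $m$ be given by Proposition \ref{collapse}.

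Since $P$ is finitely presented, there is an embedding $\iota:P \rightarrow U$. For each $c \in S$ fix a word $\iota(c)$ in $A$ representing its image, and let $\Lambda$ bound the lengths of these words. Extend $\iota$ to words by substitution, without cancellation. Define
$$G=\langle A,s \mid R,\ \iota(T),\ sa=\iota(a)s \ \ (a \in A^{\pm1}) \rangle.$$
The words of $\iota(T)$ are null in $U$. So $G$ is the ascending HNN extension of $U$ along the injective endomorphism $\iota|_U$, and it contains $U$. Below, balls and the subgroups $N(\cdot)$ refer to this presentation of $G$.

The following lemma lets us push a loop of $G$ into $U$. The loop may become exponentially long, but it stays in a ball of linear radius.

\begin{lemma} \label{push}
Let $v$ be a word in $A$ whose prefixes represent elements of $B(D)$. Then the prefixes of $\iota(v)$ represent elements of $B(D+\Lambda+2)$, and $svs^{-1}\iota(v)^{-1} \in N(B(D+2))$.
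\end{lemma}

\begin{proof}
If $v'$ is a prefix of $v$, then $\iota(v')=sv's^{-1} \in B(D+2)$. A prefix of $\iota(v)$ is such a word $\iota(v')$ followed by at most $\Lambda$ letters. This proves the first claim. For the second, transform $sv$ into $\iota(v)s$ by moving $s$ to the right. Each relation is applied directly after a prefix of the form $\iota(v')$.
\end{proof}

Put $D_k=1+k(\Lambda+2)$ and let $a \in A^{\pm1}$. By Lemma \ref{push}, (\ref{conj}) and induction on $k \geq 0$, the prefixes of $\iota^k(a)$ represent elements of $B(D_k)$, and
\begin{equation} \label{power}
s^kas^{-k}\,\iota^k(a)^{-1} \in N(B(D_k)).
\end{equation}

Let $w$ be a null word of $G$ of length $n \geq 1$. The exponent sum of $s$ in $w$ is zero. So in the free group
$$s^nws^{-n}=\prod_j s^{n_j}a_js^{-n_j}, \qquad 0 \leq n_j \leq 2n,$$
where the $a_j$ are the letters of $w$ that belong to $A^{\pm1}$. Each partial product equals $s^nw's^{-k}$ for a prefix $w'$ of $w$ and some $0 \leq k \leq 2n$. It therefore lies in $B(4n)$.

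Let $W=\prod_j \iota^{n_j}(a_j)$ and $D=4n+D_{2n}$. The prefixes of $W$ represent elements of $B(D)$. Replacing the factors one at a time and using (\ref{power}), we get
\begin{equation} \label{wW}
s^nws^{-n}\,W^{-1} \in N(B(D)).
\end{equation}

The word $W$ is written in $A$ and is null in $G$, hence in $U$. By Proposition \ref{collapse} it is a product of words $ur^{\pm1}u^{-1}$, with $r \in T$ and $u$ representing an element of $Z_m(W)$. Apply $\iota$ to this product. Since the words of $\iota(T)$ are relators of $G$, we obtain $\iota(W) \in N(\iota(Z_m(W)))$.

Now $\iota$ sends each generator of $P$ into $B(\Lambda)$. It sends a prefix $v$ of $W$ to $svs^{-1} \in B(D+2)$. Therefore
$$\iota(W) \in N(B(D')), \qquad D'=m(D+\Lambda+2).$$
By Lemma \ref{push} we have $sWs^{-1} \in N(B(D'))$. Together with (\ref{wW}) and (\ref{conj}) this gives
$$w \in N(B(D'+n+1)).$$

The number $D'+n+1$ is at most a constant times $n$. By Lemma \ref{ball} we conclude that $\EDiam(n) \leq Cn$.

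By the Novikov--Boone theorem there is a finitely presented group with unsolvable word problem. It embeds in $G$, so the word problem of $G$ is unsolvable. By Section 2, $\IDiam$ has no computable upper bound. This completes the proof of Theorem \ref{main}.

\medskip
\textbf{Proof of Theorem \ref{manifold}}

For $d \geq 4$ every finitely presented group is the fundamental group of a closed smooth $d$-manifold. Take such a manifold for $G$, with any Riemannian metric. Bridson and Riley \cite{BR} prove that the intrinsic and extrinsic diameter functions for filling discs in the universal cover of a closed Riemannian manifold are $\simeq$-equivalent to $\IDiam$ and $\EDiam$ of its fundamental group. So the statement follows from Theorem \ref{main}.

\section{Groups of small intrinsic diameter}

It remains to prove the ``if'' part of Theorem \ref{intrinsic}. The notation of Sections 3 and 4 is no longer in force. Call a finitely generated group \emph{good} if it is an undistorted subgroup of a finitely presented group with polynomially bounded $\IDiam$. Undistorted subgroups of good groups are good. We use two known results.

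\begin{theorem}[\cite{BORS}] \label{bors}
A finitely generated group with word problem in NP is an undistorted subgroup of a finitely presented group with polynomially bounded Dehn function.
\end{theorem}

The diameter of a diagram is at most its number of edges, so such a group is good.

\begin{theorem}[\cite{MR}] \label{mr}
Let $E$ be a finite non-abelian simple group. Every function $E^k \rightarrow E$ is given by a word in $k$ variables with constants in $E$.
\end{theorem}

\textbf{1. The rope trick with control of the diameter}

Let $\mathcal{W}$ and $\mathcal{R}$ be sets of words in a finite alphabet. We say that $\mathcal{W}$ \emph{follows from} $\mathcal{R}$ if there is a polynomial $p$, such that each $w \in \mathcal{W}$ is freely equal to a product of words $ur^{\pm1}u^{-1}$ with $r \in \mathcal{R}$ and $|u|,|r| \leq p(|w|)$. The number of factors is not restricted. This relation is transitive. It holds whenever the words of $\mathcal{W}$ can be reduced to the empty word, by free moves and relations from $\mathcal{R}$, through words of polynomial length.

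A set of null words \emph{spans} a finitely generated group if the set of all null words follows from it. By (\ref{ND}), a group spanned by a finite set is finitely presented and has polynomially bounded $\IDiam$.

\begin{lemma} \label{hnn}
Let $H$ and $X$ be finitely generated groups, let $L \leq H$ be generated by a possibly infinite set of words $\Sigma$, and let $\psi:L \rightarrow X$ be a homomorphism. Suppose that there is $C$ such that each $\psi(\sigma)$, $\sigma \in \Sigma$, is given by a word of length $\leq C$, and each $l \in L$ is a product of at most $C|l|_H$ words from $\Sigma^{\pm1}$ of length $\leq C|l|_H$. Put
$$J=\langle H \times X,\ t \mid tlt^{-1}=l\psi(l) \ \ (l \in L) \rangle.$$
Then $X$ is undistorted in $J$. Moreover, $J$ is spanned by the null words of $H$ and of $X$, the commutators of generators of $H$ with generators of $X$, and the relations $t\sigma t^{-1}=\sigma\psi(\sigma)$ for $\sigma \in \Sigma$.
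\end{lemma}

\begin{proof}
By assumption $|l\psi(l)|_{H \times X} \leq C'|l|_H$ for some $C' \geq 1$. Killing $X$ and $t$ defines a retraction $\pi:J \rightarrow H$.

Let $w$ be a word of length $n$ representing an element of $H \times X$. If $w$ involves $t$, then by Britton's lemma it has a subword $tvt^{-1}$ with $v=l$, or $t^{-1}vt$ with $v=l\psi(l)$, where $l \in L$ and $v$ does not involve $t$. Replace this subword by a shortest word of $H \times X$ for the same element. Repeat until no $t$ is left.

Every word in this process arises from $w$ by replacing disjoint subwords $w'$ with shortest words for elements $l$ or $l\psi(l)$, where $l=\pi(w')$. Since $|l|_H \leq |w'|$, all these words have length $\leq C'n$. So $H \times X$ is undistorted in $J$, and hence so is $X$.

Each replacement can be made through words of length $O(n^2)$. Write $l=\prod \sigma_j^{\pm1}$ as in the hypothesis. Use a null word of $H \times X$ to change $v$ into $\prod \sigma_j^{\pm1}$ or $\prod (\sigma_j\psi(\sigma_j))^{\pm1}$. Move the stable letter across this product, and use one more null word of $H \times X$ to shorten the result. If $w$ is null, the process ends with a null word of $H \times X$. Finally, the null words of $H \times X$ follow from those of $H$ and $X$ and the commutators.
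\end{proof}

\begin{lemma} \label{rope}
Let $L$ be a good group with a finite generating alphabet $\Sigma$, and let $X$ be a quotient of $L$, with the same alphabet. If $X$ is spanned by the null words of $L$ together with a finite set $\mathcal{R}_0$, then $X$ is good.
\end{lemma}

\begin{proof}
Let $L$ be undistorted in a finitely presented group $H$ with polynomially bounded $\IDiam$. For a word $v$ in $\Sigma$, let $v_H$ be the result of spelling its letters in the generators of $H$, and let $v_X$ be its copy in the generators of $X$. Apply Lemma \ref{hnn} to the quotient map $\psi$. Let $T$ be the finite set consisting of the defining relators of $H$, the commutators, the relations $t\sigma_Ht^{-1}=\sigma_H\sigma_X$ for $\sigma \in \Sigma$, and $\mathcal{R}_0$.

As $v$ ranges over the null words of $L$, the words $v_H$ follow from $T$. So do the words $tv_Ht^{-1}(v_Hv_X)^{-1}$. Hence the words $v_X$ follow from $T$, and then so do all null words of $X$. By Lemma \ref{hnn}, $T$ spans $J$ and $X$ is undistorted in $J$.
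\end{proof}

\textbf{2. Encoding a computation}

Let $K$ be a group with a finite generating set $A$ and word problem in EXPTIME. Take a deterministic Turing machine with one two-sided tape that solves the word problem within $h(n)=2^{n^k+k}$ steps. After halting it repeats its last configuration. Let $\tau(w,i,j)$ be the content of cell $j$ at time $i$ on input $w$, including the state if the head is in that cell. The content at time $i$ is a fixed function of the contents of cells $j-1$, $j$, $j+1$ at time $i-1$.

Identify the possible contents with elements of a large alternating group $E$, generated by $e_1$ and $e_2$. We arrange the machine and the identification so that, at the end, cells $1$ and $2$ contain $e_1$ and $e_2$ if $w$ is null in $K$, and both contain the identity of $E$ otherwise.

Consider triples $c=(w,i,j)$ with $0 \leq i \leq h(|w|)$ and $|j| \leq h(|w|)-i+2$. If $i>0$, then $c$ has three predecessors $c^-,c^0,c^+$ among these triples, obtained by replacing $(i,j)$ with $(i-1,j-1)$, $(i-1,j)$, $(i-1,j+1)$. By Theorem \ref{mr} there is a word $\Delta$ with constants in $E$, such that
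$$\tau(c)=\Delta(\tau(c^-),\tau(c^0),\tau(c^+)) \qquad (i>0).$$
The triples $(w,h(|w|),1)$ and $(w,h(|w|),2)$ are the \emph{outputs} of $w$.

Encode triples by positive words in letters $z_0,z_1$, writing $i$ and $j$ in binary. Pad the codes so that the length $|c| \geq |w|$ depends only on $|w|$ and is polynomially bounded in it. In polynomial time we can recognize codes and outputs, find predecessors, and compute $\tau(c)$ when $i=0$.

Let $Y=F(b,z_0,z_1)$ and $\beta_c=cbc^{-1} \in Y$, where $c$ stands for its code. The $\beta_c$ are part of the standard free basis of the normal closure of $b$. So they freely generate a subgroup $Y_0$. A reduced word of length $n$ in $Y_0$ is a product of at most $n$ elements $\beta_c^{\pm1}$ with $|c| \leq n$, one for each occurrence of $b^{\pm1}$. We can test membership in $Y_0$ and find this product in polynomial time.

\medskip
\textbf{3. A group that records the computation}

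Let $X_0$ be the quotient of $F(A) * E$ by the relators $[e_1,w]$ and $[e_2,w]$, for all null words $w$ of $K$. We use $A \cup E$ as its generating set.

These relators and the multiplication table of $E$ span $X_0$. To see this, use the table to write a null word as $v_0g_1v_1 \cdots g_dv_d$, where the $v_i$ are words in $A$ and $g_i \in E \setminus \{1\}$. Its image in $K * E$ is trivial. So if $d>0$, then some $v_i$ with $0<i<d$ is null in $K$. Spell $g_{i+1}$ in $e_1,e_2$, move it across $v_i$, and merge it with $g_i$. This decreases $d$ and leaves a shorter word. When $d=0$ the word is freely trivial, since $X_0$ retracts onto $F(A)$.

Define
$$X=\langle Y \times X_0,\ t \mid t\beta_ct^{-1}=\beta_c\,\tau(c) \ \text{ for all triples } c \rangle,$$
and put $\zeta_c=\beta_c^{-1}t\beta_ct^{-1}$. By Lemma \ref{hnn}, $X_0$ is undistorted in $X$. By the same lemma, $X$ is spanned by the table of $E$, the commutators of generators of $Y$ with generators of $X_0$, and the words
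\begin{equation} \label{span}
\zeta_c\,\tau(c)^{-1} \ \ (c \text{ a triple}), \qquad [e_1,w],\ [e_2,w] \ \ (w \text{ null in } K).
\end{equation}

\medskip
\textbf{4. A group that records only the rules}

Let $M$ be the multiple HNN extension of $F(A) * E$ with a stable letter $u_c$ for each triple $c$, whose only new relations are $[u_c,w]=1$ for $c$ an output of $w$. Here $w$ ranges over all words in $A$. The associated subgroups are cyclic or trivial, and each step of Britton reduction deletes two letters. So we can decide whether a word of $M$ is null in time polynomial in its length, counting the lengths of the indices.

For $c=(w,i,j)$ put $u'_c=\tau(c)$ if $i=0$, and $u'_c=\Delta(u_{c^-},u_{c^0},u_{c^+})$ if $i>0$. Define
$$L=\langle Y \times M,\ t,\ t' \mid t\beta_ct^{-1}=\beta_cu_c,\ \ t'\beta_ct'^{-1}=\beta_cu'_c \ \text{ for all triples } c \rangle.$$
This is an HNN extension, whose associated subgroups are $Y_0$ and the graphs of two homomorphisms $Y_0 \rightarrow M$. Since $u_c=\zeta_c$ in $L$, it is generated by the finite set $A \cup E \cup \{b,z_0,z_1,t,t'\}$.

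The word problem of $L$ is solvable in polynomial time. Indeed, Britton reduction of a word of length $n$ takes at most $n$ steps. No step increases the number of letters from $Y$. Each step creates $O(n)$ letters of $M$, with indices of length $\leq n$. To test whether a step is possible, we test membership in $Y_0$, evaluate one of the two homomorphisms, and solve the word problem in $M$. By Theorem \ref{bors} the group $L$ is good.

If $c$ is an output of $w$, then $[\tau(c),w]=1$ in $X_0$, whether or not $w$ is null in $K$. So $u_c \mapsto \tau(c)$ defines a homomorphism $M \rightarrow X_0$, and it sends $u'_c$ to $\tau(c)$. Sending both $t$ and $t'$ to $t$, we obtain an epimorphism $L \rightarrow X$. We add $t'$ to the generators of $X$ and $t't^{-1}$ to its spanning set.

Let $\mathcal{R}$ consist of $t't^{-1}$ and the null words of $L$. It contains the table of $E$ and the commutators from step 3. In $L$ we have $\zeta_c=u_c$ and $\beta_c^{-1}t'\beta_ct'^{-1}=u'_c$. Hence the relations
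\begin{equation} \label{rules}
\zeta_c=\tau(c) \ \ (i=0), \qquad \zeta_c=\Delta(\zeta_{c^-},\zeta_{c^0},\zeta_{c^+}) \ \ (i>0)
\end{equation}
follow from $\mathcal{R}$. So do the words $[\zeta_c,w]$, for $c$ an output of $w$.

\medskip
\textbf{5. The cone over the computation tree}

We show that the words (\ref{span}) follow from $\mathcal{R}$. Fix a word $w$ in $A$. Let $N_w$ be the subgroup of the free group generated by the table of $E$ and by the words $grg^{-1}$, where $g \in E$ is a single letter and $r$ is the relator (\ref{rules}) of a triple $c$ with first entry $w$. All these triples have the same length $|c|$, and the generators of $N_w$ have length $O(|c|)$.

Write $u \sim v$ if $N_wu=N_wv$. This relation is preserved by right multiplication. By the table, every word in the letters of $E$ is equivalent to the single letter that it represents. We claim that for all $c=(w,i,j)$
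\begin{equation} \label{tree}
g\,\zeta_c^{\pm1} \sim g\,\tau(c)^{\pm1} \qquad \text{for every } g \in E.
\end{equation}

The statement with the minus sign follows from the one with the plus sign, applied to the letter $g\tau(c)^{-1}$. We prove the latter by induction on $i$. For $i=0$ it holds by the definition of $N_w$. For $i>0$ we have $g\zeta_c \sim g\Delta(\zeta_{c^-},\zeta_{c^0},\zeta_{c^+})$. Read the last word from left to right. By the inductive hypothesis and the table, after each factor of $\Delta$ we can replace the part already read by a single letter of $E$. At the end we obtain the letter $g\Delta(\tau(c^-),\tau(c^0),\tau(c^+))=g\tau(c)$. This proves (\ref{tree}).

Unwinding the induction gives a disc whose pieces are glued along a tree of height up to $h(|w|)$. Each piece is within one edge of the base point, so the height of the tree has no effect on the diameter.

By (\ref{tree}) we have $\zeta_c\tau(c)^{-1} \in N_w$. So these words follow from the table and (\ref{rules}), and hence from $\mathcal{R}$. Now let $w$ be null in $K$. Its outputs $c$ have $\tau(c)=e_1$ and $e_2$, and $|c|$ is polynomial in $|w|$. So the words $[e_1,w]$ and $[e_2,w]$ follow from the words $[\zeta_c,w]$ and $\zeta_c\tau(c)^{-1}$.

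Thus $\mathcal{R}$ spans $X$. By Lemma \ref{rope} the group $X$ is good, and therefore so is $X_0$.

\medskip
\textbf{6. Embedding $K$}

Let $L_0$ be the kernel of the map $X_0 \rightarrow E$ that kills $A$. It has finite index in $X_0$, so it is good. It is generated by the elements $a_g=gag^{-1}$ with $a \in A$ and $g \in E$.

The map $X_0 \rightarrow K * E$ sends $L_0$ onto the free product of the conjugates $gKg^{-1}$. Projecting to the factor $K$, we obtain an epimorphism $L_0 \rightarrow K$ with $a_1 \mapsto a$ and $a_g \mapsto 1$ for $g \neq 1$.

For a word $w$ in $A$ let $w_g$ be its copy in the letters $a_g$. If $w$ is null in $K$, then $w_1w_{e_1}^{-1}$ is null in $L_0$. So $K$, with the alphabet $\{a_g\}$, is spanned by the null words of $L_0$ together with the finitely many letters $a_g$, $g \neq 1$. By Lemma \ref{rope} the group $K$ is good. This completes the proof of Theorem \ref{intrinsic}.

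\end{document}
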